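\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\cala}{\mathcal{A}}
\newcommand{\IV}{\mathbb{V}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\CB}{CB}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwopre}{Theorem 2 (preliminary version: no marked points)}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}

\renewcommand{\thesubsection}{\arabic{section}.{\sc\alph{subsection}}}

\title{Conformal nets on Riemann surfaces: comparison of conformal blocks}
\author{Claude}
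\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bartels, Douglas, and Henriques used a conformal net of finite index to attach a Hilbert space to every topological surface, and conjectured that these spaces are the conformal blocks of vertex algebra theory. We show that a complex structure on the surface singles out a vector in this Hilbert space, and that these vectors satisfy Segal's sewing axiom. Their components are conformal blocks for the vertex operator algebra of the net. The resulting comparison map is injective and projectively flat, and it is an isomorphism when the vertex algebra is strongly rational. This proves the conjecture, in every genus, for all unitary strongly rational theories. We deduce a formula for the invariant inner product on conformal blocks in terms of the vacuum module.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

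\subsection*{Three approaches to conformal blocks}
A chiral conformal field theory attaches to a Riemann surface a vector space of correlation functions, its \emph{space of conformal blocks}. Physics predicts that these spaces form a vector bundle over moduli space, with a projectively flat connection, a factorization rule, and an inner product that the connection preserves. Each of the three mathematical formalisms for chiral conformal field theory gives access to only part of this picture.

For a vertex operator algebra, conformal blocks are the solutions of the Ward identities \cite{TUY,FBZ}. If the algebra is \emph{strongly rational} (simple, self-dual, of CFT type, rational, and $C_2$-cofinite), then the connection and the factorization rule are theorems \cite{DGT1,DGT2}, but the definition does not suggest an inner product. Segal's notion of a weak conformal field theory \cite{Seg} asks that conformal blocks be vectors in the state space of the boundary of a surface. Examples have been hard to construct. Finally, Bartels, Douglas, and Henriques \cite{BDH2} start from a conformal net $\cala$ of finite index, and fuse copies of its vacuum sector into a Hilbert space $V(\Sigma)$. Here unitarity is automatic. But $\Sigma$ is only a topological surface, and the construction offers no way to read an element of $V(\Sigma)$ as a correlation function.

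The main conjecture of \cite{BDH2} is that the first and the third approach agree. If $X$ is a closed Riemann surface obtained by filling the $n$ boundary circles of $\Sigma$ with discs, there should be a unitary isomorphism
\begin{equation}\label{eq:conj}
V(\Sigma)\;\cong\bigoplus_{\lambda_1,\ldots,\lambda_n}\CB(X;\lambda_1,\ldots,\lambda_n)^*\otimes H_{\lambda_1}\otimes\cdots\otimes H_{\lambda_n},
\end{equation}
canonical up to phase. The $H_\lambda$ are the irreducible sectors of $\cala$, and $\CB^*$ is the space of coinvariants of the corresponding vertex algebra. Since Henriques and Tener have now attached a unitary vertex operator algebra $\IV$ to every positive energy conformal net \cite{HT2}, both sides of \eqref{eq:conj} have a meaning. We prove the conjecture for strongly rational $\IV$, by first constructing the missing Segal theory.

\subsection*{The vector associated to a Riemann surface}
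Throughout the paper, $\cala$ is an irreducible, diffeomorphism covariant conformal net of positive energy and finite index. We write $\doteq$ for equality up to a nonzero scalar.

\begin{thmone}
Every compact Riemann surface $\Sigma$ with smooth boundary determines, up to a nonzero scalar, a vector $Z_\Sigma\in V(\Sigma)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item It is natural under holomorphic and antiholomorphic isomorphisms, and it is the vacuum vector if $\Sigma$ is a disc.
\item If $\Sigma$ is connected, then $Z_\Sigma$ is cyclic for $\cala(J)$, for every interval $J\subset\partial\Sigma$.
\item If $\Sigma=\Sigma_1\cup_S\Sigma_2$ is glued along a union of circles $S$, then
\[
Z_\Sigma\doteq Z_{\Sigma_1}\otimes\kappa Z_{\Sigma_2}\quad\text{in}\quad V(\Sigma)\cong V(\Sigma_1)\otimes_{\cala(S)}V(\Sigma_2),
\]
where $\kappa\in\cala(S)$ is an invertible central element that does not depend on the surfaces.
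\end{enumerate}
\end{thmone}

Part (ii) is a Reeh--Schlieder theorem for Riemann surfaces. Part (iii) is Segal's sewing axiom, in projective form.

\subsection*{Comparison with vertex algebras}
We first state the comparison in its simplest form.

\begin{thmtwopre}
Suppose that $\IV$ is strongly rational. For every closed connected Riemann surface $X$, the dual of $V(X)$ is isomorphic to the space of conformal blocks of $\IV$ on $X$, canonically up to a scalar. The isomorphism intertwines the two projective actions of the mapping class group.
\end{thmtwopre}

Now let $\Sigma$ and $X$ be as in \eqref{eq:conj}, with $n\ge1$ and $X$ connected. For $\lambda=(\lambda_1,\ldots,\lambda_n)$, put
\[
V(\Sigma;\lambda):=\hom_{\cala(\partial\Sigma)}\big(V(\Sigma),H_{\lambda_1}\otimes\cdots\otimes H_{\lambda_n}\big).
\]
This finite dimensional Hilbert space is the dual of the multiplicity space considered in \cite{BDH2}.

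\begin{thmtwo}
The formula $\Phi(T)=TZ_\Sigma$ defines an injective linear map
\[
\Phi:V(\Sigma;\lambda)\to\CB(X;\lambda).
\]
It takes gluing along circles to the sewing of conformal blocks, up to the factor $\kappa$. When the complex structure varies, it takes constant sections to projectively horizontal sections. If $\IV$ is strongly rational, then $\Phi$ is an isomorphism.
\end{thmtwo}

Normalizing $\|Z_\Sigma\|=1$ makes $\Phi$ canonical up to one phase, independent of $\lambda$, and gives \eqref{eq:conj}.

\subsection*{The inner product}
For the word `unitary' in \eqref{eq:conj} to have content, the inner product transported by $\Phi$ needs a description within vertex algebra theory. Choose disjoint arcs that cut $\Sigma$ into a disc. Their doubles are circles that cut the double $\Sigma\cup\bar\Sigma$ into a sphere with holes. Sewing the vacuum correlation functions of that sphere, with the vacuum module on every circle, gives a conformal block $\Psi$ on $\Sigma\cup\bar\Sigma$.

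\begin{thmthree}
Let $\{\phi_{\lambda,a}\}_a$ be the image under $\Phi$ of an orthonormal basis of $V(\Sigma;\lambda)$. Then the factorization of $\Psi$ along $\partial\Sigma$ is
\[
\Psi\;\doteq\;\sum_\lambda\sum_a\phi_{\lambda,a}\otimes\overline{\phi_{\lambda,a}}.
\]
This identity determines the inner products on the images of $\Phi$, up to one overall scalar.
\end{thmthree}

\begin{example*}
Let $\IV$ be strongly rational and let $\Sigma$ be an annulus. Then $\Psi$ is the $S$-transform of the vacuum trace function, and the positivity expressed by Theorem 3 is that of the matrix entries $S_{0\lambda}$.
\end{example*}

By \cite{OAI}, every simple unitary strongly rational vertex operator algebra generates a conformal net of finite index, and by \cite[Thm.~B]{HT2} it is the vertex algebra of that net. We therefore have:

\begin{cor*}
The bundles of conformal blocks of a simple unitary strongly rational vertex operator algebra are the bundles of \cite{BDH2}, in every genus. The formula of Theorem 3 defines a positive definite inner product on them, which the connection preserves up to scale.
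\end{cor*}

For WZW models the finite index property is in \cite{Te2}, so the corollary holds for them independently of \cite{OAI}.

\begin{remark*}
Two limitations should be noted. We do not prove that $\Phi$ is surjective without assuming that $\IV$ is strongly rational; everything else in Theorems 1--3 holds for all nets of finite index. Also, we do not normalize the scalars, so our Segal theory is projective, as is the construction of \cite{BDH2}.
\end{remark*}

\subsection*{Earlier work}
The comparison of nets and vertex algebras in genus zero began with Wassermann \cite{Was}. It was developed by Carpi--Kawahigashi--Longo--Weiner \cite{CKLW}, Gui \cite{Gui}, and Tener \cite{Te2}, and the recent preprint \cite{OAI} establishes an equivalence of braided tensor categories for all unitary strongly rational theories. Andersen and Ueno obtained the unitarity of the $SU(n)$ conformal blocks in higher genus by showing that a modular functor is determined by its genus zero data \cite{AU1,AU2}. In view of \cite{OAI} and of the work of Damiolini and Woike \cite{DW}, one expects that method to yield abstract isomorphisms of modular functors, and hence some invariant inner product, in the generality of our corollary. It does not yield the vectors $Z_\Sigma$, the formula for $\Phi$, or Theorem 3, and it says nothing about nets whose vertex algebra is not known to be rational. Our proofs of Theorems 1--3 use neither that method nor the genus zero equivalence.

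Segal theories were constructed for lattices by Posthuma \cite{Pos} and for free fermions by Tener \cite{Te1}. The result closest to Theorem 1 is due to Henriques and Tener \cite{HT3}, who treat the vacuum sector of an arbitrary conformal net in genus zero. Our Proposition~\ref{prop:bounded} is a form of their boundedness theorem. We prove the form that we need, and the idea of obtaining it from the split property by averaging over rotations is taken from \cite{HT3} and \cite[App.~A]{Xu}. The idea that surfaces with thin parts should give bounded local operators is due to Henriques \cite{Hen}; see also \cite{Te2}.

\subsection*{Factorization along intervals}
A connected surface with boundary is a disc with bands attached. In Section~\ref{sec:vector}, we associate to a band a bounded operator between vacuum sectors. The interval factorization theorem of \cite{BDH2} lets us apply that operator on any surface that contains the band, and $Z_\Sigma$ is the result of applying such operators to the vacuum vector. Disjoint bands give commuting operators, and an argument about arcs shows that this suffices to make $Z_\Sigma$ well defined. Section~\ref{sec:sewing} proves the sewing formula. Vertex algebras are used only in Section~\ref{sec:blocks}.

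\section{Conformal nets}

The net $\cala$ is split \cite{MTW} and strongly additive \cite{LX}, so it extends to a coordinate-free conformal net \cite{BDH1}. Thus every oriented interval $J$ has a von Neumann algebra $\cala(J)$, with an anti-isomorphism $a\mapsto a^\op$ onto $\cala(\bar J)$. For a disjoint union of intervals we take the spatial tensor product. There are finitely many irreducible sectors $H_\lambda$, $\lambda\in\Lambda$ \cite{KLM}. On each of them $L_0$ is diagonalizable and positive \cite{Wei}. We write $H_0$ for the vacuum sector and $\bar\lambda$ for the dual label. Haag duality and the theorems of Reeh--Schlieder and Bisognano--Wichmann for $H_0$ can be found in \cite{GF}.

Riemann surfaces and their subsurfaces are compact and have smooth boundary. A subsurface may share part of its boundary with the ambient surface. We call a surface \emph{bordered} if none of its components is closed.

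\subsection{The Hilbert space associated to a surface}
We use the following results of \cite[Sec.~2]{BDH2}. All isomorphisms in the statement are canonical up to phase.

\begin{theorem}[Bartels--Douglas--Henriques]\label{thm:BDH}
To each compact oriented topological surface $\Sigma$ with smooth boundary is associated a nonzero $\partial\Sigma$-sector $V(\Sigma)$, such that:
\begin{enumerate}[\rm(V1)]
\item Disjoint unions go to tensor products, a disc goes to the vacuum sector, and $S^1\times[0,1]$ goes to $\bigoplus_\lambda H_\lambda\otimes H_\lambda^*$.
\item A homeomorphism $f$ that is smooth on the boundary induces a unitary $V(f)$, or an antiunitary if $f$ reverses orientation. If $f$ is supported in a half-disc at the boundary, then $V(f)$ is the action of the local unitary that implements $f|_{\partial\Sigma}$.
\item If $\Sigma_1$ and $\Sigma_2$ are glued along a compact $1$-manifold $M$, and the trivalent graph $\partial\Sigma_1\cup_M\partial\Sigma_2$ has a compatible smooth structure, then
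\[
V(\Sigma_1\cup_M\Sigma_2)\cong V(\Sigma_1)\boxtimes_{\cala(M)}V(\Sigma_2).
\]
These unitaries are natural, and they are associative for gluings along disjoint $1$-manifolds.
\item The multiplicities in $V(\Sigma)$ are finite, and are computed from the fusion rules of $\cala$ by summing over the labelings of a pair-of-pants decomposition.
\end{enumerate}
\end{theorem}

\subsection{Annuli}
An \emph{annulus} is the region between two nested smooth Jordan curves, which are allowed to touch. A \emph{lifted} annulus has in addition parametrizations of the two curves, and a homotopy class of isotopies between them. We write $A_r=\{r\le|w|\le1\}$. A complex structure on a disc $D$ determines a vacuum vector $\Omega\in V(D)$. The next facts are from \cite{HT1} and \cite[Sec.~4]{HT2}.

\begin{enumerate}[(A1)]
\item A central extension of the semigroup of lifted annuli acts on every sector by bounded operators $\pi(A)$. The action is continuous and holomorphic, extends the action of diffeomorphisms, and satisfies $\pi(A_r)\doteq r^{L_0}$. If the outer boundary of $A_s$ moves with velocity $\xi$, then $\partial_s\pi(A_s)=-L(\xi)\pi(A_s)$ modulo multiples of $\pi(A_s)$, where $L(w^{n+1}\partial_w)=L_n$.
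\item If $A$ is localized in an interval $I$, then $\pi(A)$ is given on all sectors by the same element of $\cala(I)$.
\item For discs $D'\subset D$, the annulus between them gives an operator $\iota_{D'\subset D}:V(D')\to V(D)$, which can be normalized to send $\Omega$ to $\Omega$. These operators compose, are natural under holomorphic and antiholomorphic maps, and commute with $\cala(J)$ for every interval $J\subset\partial D'\cap\partial D$.
\end{enumerate}

More generally, suppose that $\Sigma$ is obtained from $\Sigma'$ by attaching an annulus $A$ along a boundary circle. Choose a homeomorphism $f:\Sigma'\to\Sigma$ that is smooth on the boundary and is the identity outside a collar. It determines a lift of $A$, and we put
\begin{equation}\label{eq:collar}
\iota_A:=V(f)\,\pi(A):V(\Sigma')\to V(\Sigma).
\end{equation}
By (V2) this does not depend on $f$, up to a scalar. We call $A$ \emph{thick} if its boundary curves are disjoint.

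\subsection{The vertex algebra of a conformal net}
Let $\IV\subset H_0$ and $M_\lambda\subset H_\lambda$ be the spaces of finite energy vectors. The next facts are from \cite[Secs.~5--9]{HT2}. They require $L_0$ to have finite dimensional eigenspaces, which we will verify in Proposition~\ref{prop:annulus}, before they are used.

\begin{enumerate}[(W1)]
\item $\IV$ is a unitary vertex operator algebra and the $M_\lambda$ are unitary modules. The smeared fields generate the local algebras in every sector. In particular, the $M_\lambda$ are simple and pairwise non-isomorphic.
\item Let $x$ be an interior point of a disc $D$, let $t$ be a local coordinate at $x$, and let $B=\{|t|\le\varepsilon\}$. For $v\in\IV$, the vector $|v(x)\rangle:=\iota_{B\subset D}(\varepsilon^{-L_0}v)$ is independent of $\varepsilon$, is holomorphic in $x$, and depends on $t$ through the usual action of coordinate changes on $\IV$.
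\item Let $B$ be a disc in the interior of a lifted annulus $A$, and let $a\in\cala(J)$ with $J\subset\partial B$. Write $A=A_1A_2$ by cutting along a circle that contains $J$ and has $B$ on its inner side, and put $A[a]:=\pi(A_1)\,a\,\pi(A_2)$. Every vector $\varepsilon^{-L_0}v\in V(B)$ is a sum $a_1\Omega+a_2\Omega$ with $a_i$ as above, and $A[v(x)]:=A[a_1]+A[a_2]$ is well defined. On $M_\lambda$ one has $A_r[v(x)]=Y(v,x)r^{L_0}$. If $A$ is localized in $I$, then $A[v(x)]\in\cala(I)$.
\item On $H_0$, the matrix coefficients of a product of operators $A[v(x)]$ between finite energy vectors are the correlation functions of $\IV$ on the sphere obtained by capping both ends, up to a scalar that does not depend on the insertions.
\end{enumerate}

\section{The vector associated to a Riemann surface}\label{sec:vector}

\subsection{Bands}
Let $\Sigma_P\subset\Sigma$ be a subsurface, and let $P$ be the closure of its complement. We call $P$ a \emph{bigon} if it is a topological disc bounded by one arc of $\partial\Sigma_P$ and one arc of $\partial\Sigma$. We call it a \emph{band} if it is a topological disc bounded by two arcs of $\partial\Sigma_P$ that alternate with two arcs of $\partial\Sigma$. The arcs in $\partial\Sigma_P$ are the \emph{incoming} ones. Since both surfaces have smooth boundary, the corners of $P$ are cusps.

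A bigon $Q$ is a localized annulus, so \eqref{eq:collar} gives an operator $\iota_Q=V(f)b$. By (A2), we may take $f$ to be supported in any neighborhood of $Q$, and $b$ to belong to the algebra of an interval in that neighborhood. Our first goal is to define a similar operator for a band.

A \emph{model} for a band $P\subset\Sigma$ is a disc $E\subset\Sigma$ that is a neighborhood of $P$ and meets $\partial\Sigma$ in two intervals. Then $P$ is a band in $E$, the surface $E_P$ consists of two discs, and $K:=\partial E\cap\partial E_P$ consists of two intervals. Let $R$ be the closure of $\Sigma\setminus E$, and let $M:=R\cap E\subset K$. We have
\[
\Sigma=R\cup_ME,\qquad\Sigma_P=R\cup_ME_P.
\]
Arc length for any Riemannian metric provides the smooth structures required in (V3). Every bounded $\cala(K)$-linear map $y:V(E_P)\to V(E)$ therefore gives an operator
\[
y^\Sigma:=1_{V(R)}\boxtimes y\;:\;V(\Sigma_P)\to V(\Sigma).
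\]

\begin{lemma}\label{lem:transport}
Let $P$, $E$, and $y$ be as above.
\begin{enumerate}[\rm(i)]
\item $y^\Sigma$ commutes with $\cala(J)$ for every interval $J\subset\partial\Sigma$ disjoint from $P$. If $y$ has dense range, so has $y^\Sigma$.
\item If $E_1\supset E$ is a larger model, then $(y^{E_1})^\Sigma\doteq y^\Sigma$.
\item Let $Q$ be a bigon, or a disjoint union of bigons, with $Q\cap P=\emptyset$ and $E\subset\Sigma_Q$. Then $\iota_Q\,y^{\Sigma_Q}\doteq y^\Sigma\iota_Q$. In particular, if $\Sigma$ is a disc, then
\begin{equation}\label{eq:transport}
y^\Sigma(\Omega\otimes\Omega)\doteq\iota_{E\subset\Sigma}\,y(\Omega\otimes\Omega).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a model $E'\subset E$ that is disjoint from $M$, $J$, and $Q$. The closure $R'$ of $E\setminus E'$ consists of two discs. By Haag duality, $V(R')$ is an invertible bimodule between $\cala(R'\cap\partial E)$ and $\cala(R'\cap E')$. Since $R'\cap\partial E\subset K$, it follows that $y=1_{V(R')}\boxtimes y'$ for some $y':V(E'_P)\to V(E')$. By associativity, $y^\Sigma\doteq1\boxtimes y'$, where the first factor is now the Hilbert space of the closure of $\Sigma\setminus E'$.

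The same expression computes $(y^{E_1})^\Sigma$, which proves (ii). The algebra $\cala(J)$ acts on the first factor only. So does $\iota_Q=V(f)b$, by the naturality of gluing, once $f$ and $b$ are chosen to be supported away from $E'$. Finally, if $y^*$ is injective then so is $1\boxtimes y^*$, because fusion is a normal $*$-functor. If $\Sigma$ is a disc, then $R$ consists of two bigons, and \eqref{eq:transport} follows from (A3).
\end{proof}

\subsection{The operator associated to a band}

\begin{proposition}\label{prop:bounded}
Let $P$ be a band in a disc $D$, and let $K=\partial D\cap\partial D_P$. There is a unique bounded $\cala(K)$-linear operator
\[
y_P:V(D_P)\to V(D)\qquad\text{with}\qquad y_P(\Omega\otimes\Omega)=\Omega.
\]
It has dense range.
\end{proposition}

\begin{proof}
Uniqueness and density follow from the Reeh--Schlieder theorem. Say that $\eta\in V(D)$ is \emph{$P$-bounded} if there is a constant $C$ such that
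\[
\|a\eta\|\le C\,\|a(\Omega\otimes\Omega)\|\qquad\text{for all }a\in\cala(K).
\]
Equivalently, $\eta=y(\Omega\otimes\Omega)$ for some $\cala(K)$-linear $y$ of norm at most $C$. For fixed $C$, such vectors form a closed convex set. By the split property, $V(D)$ is a normal $\cala(K)$-module. Since $\Omega\otimes\Omega$ is cyclic and separating for $\cala(K)$, the $P$-bounded vectors are dense. We must show that $\Omega$ is one of them.

We first prove the following claim. \emph{Let $D'$ be a disc in the interior of $P$, and let $\eta\in V(D')$ be $P'$-bounded for some band $P'\subset D'$. Then $\iota_{D'\subset D}\,\eta$ is $P$-bounded.} Write $\eta=y(\Omega\otimes\Omega)$. Join the two components of $D_P$ to the two components of $D'_{P'}$ by disjoint strips in $P\setminus D'$ that avoid $P'$. Let $\Sigma$ be the union of $D_P$, the strips, and $D'$. This is a disc, $P'$ is a band in it, and $D'$ is a model for that band. Moreover, $D_P\subset\Sigma_{P'}$ and $K\subset\partial\Sigma$. The bounded operator
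\[
\iota_{\Sigma\subset D}\circ y^\Sigma\circ\iota_{D_P\subset\Sigma_{P'}}:V(D_P)\to V(D)
\]
is $\cala(K)$-linear, and by \eqref{eq:transport} it sends $\Omega\otimes\Omega$ to a nonzero multiple of $\iota_{D'\subset D}\,\eta$. This proves the claim.

Now choose discs $D_1\subset D_2$ in the interior of $P$ that are round and concentric in some chart, and bands $P_i\subset D_i$, such that $D_1$ lies in the interior of $P_2$. Let $R_\theta$ denote rotation about the common center. By density, there is a $P_1$-bounded vector $\eta_1$ with $\langle\eta_1,\Omega\rangle\ne0$. Put $\eta_2=\iota_{D_1\subset D_2}\,\eta_1$.

For each $\theta$, the vector $R_\theta\eta_1$ is bounded for the rotated copy of $P_1$. By the claim, $R_\theta\eta_2$ is $P_2$-bounded. By Baire's theorem, the constant is uniform on some interval $[\theta_0,\theta_0+2\pi/k]$, with $k$ a positive integer. Hence
\[
\eta_3:=\int_{\theta_0}^{\theta_0+2\pi/k}R_\theta\eta_2\,d\theta
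\]
is $P_2$-bounded. Applying the claim to the rotated copies of $P_2$, we see that
\[
\sum_{j=1}^k\iota_{D_2\subset D}\,R_{2\pi j/k}\,\eta_3=2\pi\langle\eta_1,\Omega\rangle\,\Omega
\]
is $P$-bounded.
\end{proof}

For a band $P$ in an arbitrary Riemann surface $\Sigma$, apply the proposition to a model, and put
\[
\iota_P:=y_P^\Sigma:V(\Sigma_P)\to V(\Sigma).
\]
If $E\subset E_1$ are models, then by \eqref{eq:transport} and uniqueness, the operator $y_P^{E_1}$ is proportional to the one that the proposition attaches to $E_1$. Any two models contain a common smaller one. So Lemma~\ref{lem:transport}(ii) shows that $\iota_P$ is independent of the model, up to a nonzero scalar.

The operators $\iota_P$, for bands as well as bigons, have dense range and commute with $\cala(J)$ for $J\subset\partial\Sigma\setminus P$. (For a bigon, $b$ has dense range on $H_0$ by (A3) and the Reeh--Schlieder theorem, hence on every sector.) If $\Sigma$ is a disc, they preserve the vacuum vector up to a scalar. Finally,
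\begin{equation}\label{eq:commute}
\iota_P\,\iota_Q\doteq\iota_Q\,\iota_P\qquad\text{for $P$ and $Q$ disjoint.}
\end{equation}
For two bands, this is the associativity in (V3), applied to disjoint models. For a band and a bigon, it is Lemma~\ref{lem:transport}(iii).

\subsection{The construction}

\begin{lemma}\label{lem:arcs}
Any two nonseparating bands in a connected surface are joined by a finite sequence of nonseparating bands in which consecutive ones are disjoint.
\end{lemma}

\begin{proof}
This is the usual surgery argument \cite{Hat}. A band is disjoint from an arc parallel to it, and disjoint arcs can be thickened to disjoint bands. So it is enough to treat properly embedded arcs $\alpha$ and $\beta$, which we may take to be transverse with distinct endpoints. Suppose they meet, and let $x$ be the last intersection point along $\beta$. Continue each of the two halves of $\alpha$ from $x$ along $\beta$ to the boundary, and push off. This gives two arcs that are disjoint from $\alpha$ and meet $\beta$ fewer times than $\alpha$ does. Their classes in $H_1(\Sigma,\partial\Sigma;\IZ/2)$ add up to $[\alpha]\ne0$, so one of them is nonseparating. Now use induction.
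\end{proof}

\begin{maintheorem}\label{thm:Z}
There are vectors $Z_\Sigma\in V(\Sigma)$, one for each bordered Riemann surface and unique up to nonzero scalars, such that $Z_D=\Omega$ for a disc $D$, disjoint unions go to tensor products, and
\begin{equation}\label{eq:Z}
Z_\Sigma\doteq\iota_PZ_{\Sigma_P}\qquad\text{for every band or bigon }P\subset\Sigma.
\end{equation}
They are natural under holomorphic and antiholomorphic isomorphisms. If $\Sigma$ is connected, then $Z_\Sigma$ is cyclic for $\cala(J)$, for every interval $J\subset\partial\Sigma$.
\end{maintheorem}

\begin{proof}
We use induction on the first Betti number. We have already seen that the assertions hold for discs. So let $\Sigma$ be connected and not a disc. For a nonseparating band $P$, the surface $\Sigma_P$ is connected and has smaller Betti number, and we put $Z^P:=\iota_PZ_{\Sigma_P}$. Since $\iota_P$ has dense range, $Z^P$ is cyclic for $\cala(J)$ whenever $J\subset\partial\Sigma\setminus P$. In particular, it is not zero.

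Let $P$ and $Q$ be disjoint nonseparating bands, and let $\Sigma_{PQ}$ be the result of removing both. The band $Q$ may separate $\Sigma_P$, but the induction hypothesis for $\Sigma_P$ covers all bands. Hence, by \eqref{eq:commute},
\[
Z^P\doteq\iota_P\iota_QZ_{\Sigma_{PQ}}\doteq\iota_Q\iota_PZ_{\Sigma_{PQ}}\doteq Z^Q.
\]
By Lemma~\ref{lem:arcs}, all the $Z^P$ are proportional. We let $Z_\Sigma$ be any one of them. Every interval of $\partial\Sigma$ has a subinterval that misses some nonseparating band, which gives cyclicity.

It remains to prove \eqref{eq:Z} when $P$ is a bigon or a separating band. Then $\Sigma_P$ has the same Betti number as $\Sigma$, so it contains a nonseparating band $Q$ disjoint from $P$. We get
\[
Z_\Sigma\doteq\iota_QZ_{\Sigma_Q}\doteq\iota_Q\iota_PZ_{\Sigma_{PQ}}\doteq\iota_P\iota_QZ_{\Sigma_{PQ}}\doteq\iota_PZ_{\Sigma_P}.
\]
The first and last steps are the nonseparating case, and the second is the induction hypothesis. Uniqueness is clear, and it implies naturality.
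\end{proof}

\subsection{Inserting discs}
Call a disc $D\subset\Sigma$ \emph{tame} if $D\cap\partial\Sigma$ is a finite, possibly empty, union of intervals. The next proposition is the form that the Ward identities take for conformal nets.

\begin{proposition}\label{prop:insert}
Let $\Sigma$ be connected and bordered, and fix $Z_\Sigma$. There is a unique family of bounded operators $\iota_D^\Sigma:V(D)\to V(\Sigma)$, indexed by tame discs, such that $\iota_D^\Sigma$ is $\cala(D\cap\partial\Sigma)$-linear and
\[
\iota_D^\Sigma\,\Omega=Z_\Sigma,\qquad\iota_D^\Sigma\,\iota_{D'\subset D}=\iota_{D'}^\Sigma.
\]
Suppose moreover that $\Sigma=\Sigma'\cup A$ with $A$ a thick annulus, and that $Z_\Sigma=\iota_AZ_{\Sigma'}$. If $B\subset\Sigma'$ is a disc that meets $\partial\Sigma'$ in one interval $J\subset\partial A$, then
\begin{equation}\label{eq:worm}
\iota_B^\Sigma(a\Omega)=\iota_A(aZ_{\Sigma'})\qquad\text{for }a\in\cala(J).
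\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $D$ meets $\partial\Sigma$. If $\Sigma$ is not a disc, then some component of the complement of $D$ either is not simply connected or meets $D$ along at least two arcs. In both cases it contains a nonseparating band of $\Sigma$ that is disjoint from $D$. Removing such bands one at a time, we reach a disc that contains $D$. The composite of the corresponding operators gives $\iota_D^\Sigma$, after rescaling. By the Reeh--Schlieder theorem, $\iota^\Sigma_D$ is determined by its value on $\Omega$ and its linearity over any one interval. This proves the compatibility for nested discs that meet $\partial\Sigma$.

If $B$ is a disc in the interior, choose an embedded path $\tau$ in $\Sigma\setminus B$ from $\partial B$ to $\partial\Sigma$. Thicken it to enlarge $B$ to a tame disc $D$, and put $\iota_B^\Sigma=\iota_D^\Sigma\,\iota_{B\subset D}$. By the previous paragraph, this depends at most on $\tau$. Two disjoint paths give the same operator, because $B$ and the two thickened paths form a single tame disc. If $\tau$ and $\tau'$ meet transversally, follow $\tau$ until it first hits $\tau'$, continue along $\tau'$, and push off. The new path is disjoint from $\tau'$ and meets $\tau$ fewer times than $\tau'$ does. By induction, all paths give the same operator. The remaining compatibilities follow by choosing the path suitably.

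For \eqref{eq:worm}, let $Q$ be a bigon and let $B\subset\Sigma_Q$ be a disc that misses $\partial\Sigma$ and meets $\partial\Sigma_Q$ in at most one interval. Enlarge $B$, inside $\Sigma_Q$, to a disc $D$ that meets $\partial\Sigma$ in an interval $K$ disjoint from $Q$. Both $\iota_Q\iota_D^{\Sigma_Q}$ and $\iota_D^\Sigma$ are $\cala(K)$-linear and send $\Omega$ to a multiple of $Z_\Sigma$. So they are proportional, and $\iota_Q\iota_B^{\Sigma_Q}\doteq\iota_B^\Sigma$. Now $A$ can be attached as two successive bigons, the first of which has $J$ in the interior of its incoming arc. It follows that $\iota_B^\Sigma=\iota_A\iota_B^{\Sigma'}$, and $\iota_B^{\Sigma'}$ is $\cala(J)$-linear.
\end{proof}

\section{Sewing}\label{sec:sewing}

\subsection{The vector associated to an annulus}
We need to know that an element of $\cala(J)$ can be inserted from either side of $J$.

\begin{lemma}\label{lem:reverse}
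Let $D$ be the unit disc, let $j$ be complex conjugation, and let $B$ be a disc in the interior of $D$ that lies in the closed lower half-plane and meets the real axis in an interval $J$. Then
\[
\iota_{B\subset D}(a\Omega)=\iota_{jB\subset D}(a^\op\Omega)\qquad\text{for }a\in\cala(J).
\]
\end{lemma}

\begin{proof}
Let $I$ be the upper half of $\partial D$, and let $\Delta$ and $\Theta$ be the modular operator and conjugation of $(\cala(I),\Omega)$. Let $g_s$, $s\in\IC$, be the one-parameter group of M\"obius transformations that fix $\pm1$, parametrized so that $g_s$ preserves $D$ for real $s$ and $g:=g_{i\pi/2}$ maps $[-1,1]$ to $I$. For $0\le\operatorname{Im}s\le\pi/2$ we have $g_sB\subset D$. The vector $\iota_{g_sB\subset D}(g_s(a)\Omega)$ is continuous on this strip and holomorphic in its interior. By the Bisognano--Wichmann theorem, real translations of $s$ act on it through the modular group. Therefore
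\[
\iota_{B\subset D}(a\Omega)=\Delta^{1/4}g(a)\Omega.
\]
Since $\Theta$ implements $j$, we get
\[
\iota_{jB\subset D}(a^\op\Omega)=\Theta\,\iota_{B\subset D}(a^*\Omega)=\Theta\Delta^{1/4}g(a)^*\Omega=\Delta^{1/4}g(a)\Omega.\qedhere
\]
\end{proof}

For a thick lifted annulus $A$, we use (V1) to view $V(A)$ as the direct sum of the spaces of Hilbert--Schmidt operators on the $H_\lambda$. The outer boundary acts by left multiplication and the inner boundary by right multiplication.

\begin{proposition}\label{prop:annulus}
There are nonzero constants $c_\lambda$ such that
\[
Z_A\doteq\bigoplus_\lambda c_\lambda\,\pi(A)|_{H_\lambda}
\]
for every thick lifted annulus $A$. In particular, $r^{L_0}$ is of trace class on each $H_\lambda$ for $r<1$.
\end{proposition}

\begin{proof}
Let $Z$ be the $\lambda$-component of $Z_{A_r}$. The circle $|w|=r$ cuts $A_{r^2}$ into two copies of $A_r$. Let $J$ be a short interval of that circle, let $B$ be a small disc adjacent to $J$ on the inside, and let $B'$ be its mirror image. Lemma~\ref{lem:reverse}, applied to a symmetric disc that contains both, shows that $\iota_B^{A_{r^2}}(a\Omega)=\iota_{B'}^{A_{r^2}}(a^\op\Omega)$. Compute the left side by applying \eqref{eq:worm} to the outer collar, and the right side by applying it to the inner collar. This gives
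\begin{equation}\label{eq:twosides}
r^{L_0}aZ=\alpha\,Za\,r^{L_0}\qquad\text{for }a\in\cala(J),
\end{equation}
where $\alpha\ne0$ is independent of $a$ and $J$.

Taking $a=1$, we see that $Z$ maps eigenspaces of $L_0$ to eigenspaces, shifting the eigenvalue by a constant. So the operator $T=Zr^{-L_0}$, defined on finite energy vectors, is a direct sum of bounded operators. It is closable, and the finite energy vectors are a core for $T^*=\bar\alpha Z^*r^{-L_0}$. Equation \eqref{eq:twosides} says that
\[
\langle aT\xi,\eta\rangle=\langle a\xi,T^*\eta\rangle
\]
for all finite energy vectors $\xi$ and $\eta$. Thus the closure of $T$ commutes with every $\cala(J)$. Since $H_\lambda$ is irreducible, $T$ is a scalar $c_\lambda$, and $c_\lambda\ne0$ because $Z_{A_r}$ is cyclic.

By \eqref{eq:Z} we have $Z_{A_{rr'}}\doteq r'^{L_0}Z_{A_r}$, so the ratios of the $c_\lambda$ do not depend on $r$. Every thick lifted annulus is some $A_r$ with its boundary reparametrized. The general case therefore follows from naturality and (V2).
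\end{proof}

\subsection{Sewing along circles}
Let $\Sigma=\Sigma_1\cup_S\Sigma_2$ with $S$ a closed $1$-manifold. Write $V(\Sigma_1)=\bigoplus_\mu U_\mu\otimes H_\mu^*$ and $V(\Sigma_2)=\bigoplus_\mu H_\mu\otimes U'_\mu$, where $\mu$ runs over the labelings of the components of $S$. Then (V3) identifies $V(\Sigma)$ with $\bigoplus_\mu U_\mu\otimes U'_\mu$. Contracting $H_\mu^*$ with $H_\mu$ gives a bounded bilinear map $V(\Sigma_1)\times V(\Sigma_2)\to V(\Sigma)$, which we denote by $\otimes$. Given constants $\kappa_\lambda$, we let $\kappa$ act on the summand $\mu$ by $\prod_i\kappa_{\mu_i}$.

\begin{maintheorem}\label{thm:sewing}
There are nonzero constants $\kappa_\lambda$, and an extension of $\Sigma\mapsto Z_\Sigma$ to surfaces with closed components, such that for every decomposition $\Sigma=\Sigma_1\cup_S\Sigma_2$ along smooth circles,
\begin{equation}\label{eq:sewing}
Z_\Sigma\doteq Z_{\Sigma_1}\otimes\kappa Z_{\Sigma_2}.
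\end{equation}
\end{maintheorem}

\begin{proof}
Suppose first that two annuli are glued along one circle. The gluing isomorphism is a map of sectors, so on the summand $\lambda$ it is composition of operators, multiplied by a nonzero constant $u_\lambda$. The $u_\lambda$ do not depend on the complex structures. By Proposition~\ref{prop:annulus} and (A1), formula \eqref{eq:sewing} holds with $\kappa_\lambda=(u_\lambda c_\lambda)^{-1}$. If an annulus is glued to a disc, then both sides are nonzero multiples of $\Omega$, by the same proposition and (A3).

Next, suppose that $\Sigma$ is bordered, and that every component of $\Sigma_1$ and of $\Sigma_2$ either meets $\partial\Sigma$ or is a disc. Let $P$ be a band of $\Sigma$ that is disjoint from $S$, say $P\subset\Sigma_1$. By associativity, the operator $\iota_P$ for $\Sigma$ is $\iota_P\otimes1$. So by \eqref{eq:Z}, the formula for $\Sigma_P$ implies the formula for $\Sigma$. By removing such bands, we can reduce each component of $\Sigma_i$ that meets $\partial\Sigma$ to a union of discs and of collars of circles in $S$. This leaves only the two cases already treated. In particular, filling holes of a surface with vacuum vectors gives the vector of the filled surface, as long as the latter is bordered.

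For a closed connected surface $X$, choose a disc $B\subset X$ and put $Z_X:=Z_{X\setminus\mathring B}\otimes\Omega$. Removing two disjoint discs at once shows that the result does not depend on $B$, up to a nonzero scalar.

In general, remove a small disc from every component of $\Sigma_1$ and of $\Sigma_2$. Formula \eqref{eq:sewing} holds for the resulting surfaces. Filling the holes with vacuum vectors, and using associativity once more, gives the formula for $\Sigma$.
\end{proof}

Theorems \ref{thm:Z} and \ref{thm:sewing} together prove Theorem 1.

\section{Conformal blocks}\label{sec:blocks}

\subsection{The comparison map}
Let $X$ be a closed connected Riemann surface with $n\ge1$ marked points $p_i$ and local coordinates $z_i$. After rescaling the coordinates, the closed discs $|z_i|\le1$ are disjoint. Let $\Sigma$ be the complement of their interiors. We parametrize its boundary by $w_i=1/z_i$, so that $\Sigma$ lies on the side $|w_i|\le1$.

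We write $\CB(X;\lambda)$ for the space of conformal blocks with the contragredient modules $M'_{\lambda_i}$ inserted at the $p_i$. Its elements are vectors $\phi$ in the algebraic completion of $M_{\lambda_1}\otimes\cdots\otimes M_{\lambda_n}$. We use the following characterization \cite[Ch.~10]{FBZ}. Let $\mathcal V$ be the vertex algebra bundle on $X$. Then $\phi$ is a conformal block if and only if, for each $m\in M'_{\lambda_1}\otimes\cdots\otimes M'_{\lambda_n}$, there is a holomorphic section of $\mathcal V^*$ on $X\setminus\{p_1,\ldots,p_n\}$ whose expansion near $p_i$, in the coordinate $w_i$, is
\[
v\mapsto\langle m,Y_i(v,w_i)\phi\rangle.
\]
Here $Y_i$ acts on the $i$-th factor. These series have finite order poles at $p_i$, for reasons of grading. Passing from $w_i$ to $z_i$ turns $Y_i$ into the action on the contragredient module, which gives the usual formulation.

\begin{proposition}\label{prop:block}
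For $T\in V(\Sigma;\lambda)$, the vector $\Phi(T):=TZ_\Sigma$ is a conformal block. The map $\Phi$ is injective.
\end{proposition}

\begin{proof}
Let $x$ be an interior point of $\Sigma$ with local coordinate $t$, let $B=\{|t|\le\varepsilon\}$, and put
\[
Z(v,x):=\iota_B^\Sigma(\varepsilon^{-L_0}v)\in V(\Sigma),\qquad v\in\IV.
\]
By Proposition~\ref{prop:insert}, we have $Z(v,x)=\iota_D^\Sigma|v(x)\rangle$ for every tame disc $D$ with $x$ in its interior. So by (W2), the functions $\langle m,TZ(v,x)\rangle$ define a holomorphic section of $\mathcal V^*$ on the interior of $\Sigma$.

Write $\Sigma=\Sigma'\cup A_r$, where $A_r=\{r\le|w_i|\le1\}$, and normalize so that $Z_\Sigma=r^{L_0}Z_{\Sigma'}$, with $L_0$ acting at the $i$-th boundary circle. For $B\subset A_r$, equation \eqref{eq:worm} says that $\iota_B^\Sigma(a\Omega)=A_r[a]Z_{\Sigma'}$. By (W3), it follows that
\[
\langle m,TZ(v,x)\rangle=\langle m,Y_i(v,w_i(x))\,r^{L_0}\,TZ_{\Sigma'}\rangle=\langle m,Y_i(v,w_i(x))\Phi(T)\rangle.
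\]
The right side is a Laurent series in $z_i$ with finite polar part that converges on the interior of $A_r$. It therefore extends the section over the punctured disc, as required. Injectivity holds because $Z_\Sigma$ is cyclic.
\end{proof}

Applied to an annulus, this shows that the pairing of $H_\mu^*$ with $H_\mu$ identifies $M_{\bar\mu}$ with the contragredient of $M_\mu$. The contraction in Theorem~\ref{thm:sewing} is thus the usual sewing of conformal blocks. If $T_1$ and $T_2$ carry dual labels $\bar\mu$ and $\mu$ on $S$, we obtain
\begin{equation}\label{eq:phisew}
\Phi(T_1\otimes T_2)=\Big(\prod\nolimits_i\kappa_{\mu_i}\Big)\cdot\big(\text{sewing of $\Phi(T_1)$ and $\Phi(T_2)$}\big),
\end{equation}
up to a nonzero scalar that is independent of $T_1$, $T_2$, and the labels.

\subsection{Flatness}
Let $X_s$ be a holomorphic family of surfaces with marked points and coordinates, with $s$ in a small disc. Lift $\partial_s$ to a meromorphic vector field on the total space with poles only along the marked points, and write it near $p_i$ as $\partial_s+\xi_i$, with $\xi_i$ vertical. By the definition of the projective connection \cite{TUY,FBZ,DGT1}, a section $\phi_s$ of the sheaf of conformal blocks is horizontal if
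\begin{equation}\label{eq:horizontal}
\partial_s\phi_s=\Big(\sum\nolimits_iL(\xi_i)+h(s)\Big)\phi_s.
\end{equation}
Here $\xi_i$ is expanded in the coordinate $w_i$, and $h$ is a scalar function that depends on the choices but not on the section. The surfaces $\Sigma_s$ are identified with each other up to isotopy, so we may regard $V(\Sigma_s;\lambda)$ as independent of $s$.

\begin{proposition}\label{prop:flat}
For $s$ near $0$, the vectors $Z_{\Sigma_s}$ can be normalized so that all the sections $s\mapsto TZ_{\Sigma_s}$ are holomorphic and satisfy \eqref{eq:horizontal}, with the same function $h$.
\end{proposition}

\begin{proof}
The flow of the lifted vector field embeds a neighborhood of $\Sigma_0\subset X_0$ holomorphically into each $X_s$. Let $\Sigma'$ be $\Sigma_0$ with thick collars removed. Then $\Sigma_s$ is obtained from the fixed surface $\Sigma'$ by attaching a holomorphic family of annuli $A_{i,s}$, whose outer boundaries $|w_i|=1$ move with velocity $-\xi_i$. By \eqref{eq:Z}, we may take $Z_{\Sigma_s}=\prod_i\pi(A_{i,s})Z_{\Sigma'}$. Since $T$ intertwines the operators $\pi(A_{i,s})$, the result follows from (A1).
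\end{proof}

Because $Z_\Sigma$ is natural, parallel transport around a loop in moduli space acts on the image of $\Phi$ as the corresponding mapping class acts on $V(\Sigma;\lambda)$, up to a scalar.

\subsection{Surjectivity}
For a strongly rational vertex operator algebra, we use three results. First, the trace functions of the simple modules are a basis of the conformal blocks on a torus with one vacuum insertion \cite{Zhu}, and all entries $S_{0i}$ of the modular $S$-matrix in that basis are nonzero \cite{Hu1}. Second, the modules form a rigid semisimple tensor category, whose associator compares the two factorizations of a conformal block on the sphere with four points \cite{Hu2}. Third, the dimensions of all spaces of conformal blocks are computed from the fusion rules by the same sum as in (V4) \cite{DGT2}.

\begin{maintheorem}\label{thm:iso}
If $\IV$ is strongly rational, then $\Phi:V(\Sigma;\lambda)\to\CB(X;\lambda)$ is an isomorphism for all $X$ and $\lambda$.
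\end{maintheorem}

\begin{proof}
By \eqref{eq:phisew}, for any system of circles that cuts $\Sigma$ in two, the image of $\Phi$ is spanned by the sewings of blocks in the images for the two pieces. The image itself does not depend on the circles. We use this twice.

Let $X$ be a torus with one marked point, labelled by the vacuum. Cut it along two parallel circles into an annulus and an annulus with a hole. For given labels, the space of blocks on each piece has dimension at most one. When it is nonzero, it is spanned by the contragredient pairing or by the module structure of some $M_\mu$, and it lies in the image of $\Phi$ by (V4). So the image of $\Phi$ for $X$ is the span of the trace functions of the modules $M_\mu$, $\mu\in\Lambda$. Cutting along the transverse cycle shows that this span contains the $S$-transform of the vacuum trace function. Since every $S_{0i}$ is nonzero, every simple $\IV$-module is one of the $M_\mu$.

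Now let $X$ be a sphere with four real marked points, labelled so that its conformal blocks are $\hom(M'_\lambda\boxtimes M_\lambda\boxtimes M_\mu,M_\mu)$. The block $\mathrm{ev}\boxtimes1$ is sewn from the evaluation map of $M_\lambda$ and the module structure of $M_\mu$, so it lies in the image of $\Phi$. Decompose it in the other channel, as an element of
\[
\bigoplus_\nu\;\hom(M'_\lambda\boxtimes M_\nu,M_\mu)\otimes\hom(M_\lambda\boxtimes M_\mu,M_\nu).
\]
By rigidity, it corresponds to the identity of $M_\lambda\boxtimes M_\mu$. So each of its components is a tensor of full rank. But each component lies in the tensor product of the images of $\Phi$ for the two pairs of pants. Hence $\Phi$ is surjective for a sphere with three points, and $\cala$ and $\IV$ have the same fusion rules.

The source and the target of $\Phi$ therefore have the same dimension in all cases, and we conclude by Proposition~\ref{prop:block}.
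\end{proof}

This completes the proof of Theorem 2. The version without marked points is the case of one point labelled by the vacuum. Indeed, $V(X)^*=V(\Sigma;0)$ by (V3), and $\CB(X)=\CB(X;0)$ by propagation of vacua.

\subsection{A formula for the inner product}
We first identify the operator of Proposition~\ref{prop:bounded} with a vertex operator.

\begin{lemma}\label{lem:pants}
Let $P$ be a band in a disc $D$, with $D_P=D_1\sqcup D_2$, and let $Q=P\cup D_2$ be the bigon complementary to $D_1$. Normalize $Q[\Omega(x)]=\iota_{D_1\subset D}$. Then, for $x$ in the interior of $D_2$,
\[
y_P\big(\xi\otimes|v(x)\rangle\big)=Q[v(x)]\,\xi.
\]
Consequently, if any bigon $Q$ contains a coordinate disc $\{|t|\le1/\rho\}$ around $x$ in its interior, then $\|Q[v(x)]\|\le C\|\rho^{L_0}v\|$, with $C$ independent of $v$.
\end{lemma}

\begin{proof}
As functions of $\xi$, both sides are bounded and $\cala(\partial D_1\cap\partial D)$-linear. The map $y_P(\Omega\otimes-)$ is $\cala(\partial D_2\cap\partial D)$-linear and preserves the vacuum, so it equals $\iota_{D_2\subset D}$. Thus both sides send $\Omega$ to $|v(x)\rangle$, and they agree by the Reeh--Schlieder theorem. For the estimate, attach $Q$ to a disc $D_1$, and choose a band that separates $D_1$ from the coordinate disc.
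\end{proof}

Let $\alpha_1,\ldots,\alpha_k$ be disjoint arcs that cut $\Sigma$ into a disc, chosen so that their doubles $\gamma_l\subset\Sigma\cup\bar\Sigma$ are real-analytic circles. Choose a holomorphic coordinate $u_l$ near $\gamma_l$ in which that circle is $|u_l|=1$. Cut the double along the $\gamma_l$, and fill in the $2k$ holes with unit discs using the coordinates $u_l$ and $1/u_l$. The result is a sphere with $2k$ marked points $x_l,x'_l$. Let $\{e_n\}$ be a homogeneous orthonormal basis of $\IV$. Its dual basis $\{e^n\}$ for the invariant bilinear form is also orthonormal. For $x$ in the interior of $\Sigma\setminus\bigcup\alpha_l$, the block $\Psi$ of the introduction is the sum of sphere correlation functions
\[
\Psi(v,x):=\sum_{n_1,\ldots,n_k}\Big\langle v(x)\prod_{l=1}^ke_{n_l}(x_l)\,e^{n_l}(x'_l)\Big\rangle.
\]
For $\phi=\Phi(T)$, write $\phi(v,x):=TZ(v,x)$. By the proof of Proposition~\ref{prop:block}, this is the block $\phi$ with $v$ inserted at $x$, and it depends only on $\phi$. Theorem 3 is the following statement.

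\begin{maintheorem}\label{thm:inner}
The series $\Psi$ converges absolutely, and
\begin{equation}\label{eq:inner}
\Psi(v,x)\doteq\sum_\lambda\sum_a\big\langle\phi_{\lambda,a}(v,x),\phi_{\lambda,a}\big\rangle,
\end{equation}
with a constant independent of $v$ and $x$. The functions $\langle\phi_{\lambda,a}(v,x),\phi_{\lambda,b}\rangle$, for all $\lambda$, $a$, $b$, are linearly independent.
\end{maintheorem}

\begin{proof}
Let $T_{\lambda,a}$ be the orthonormal bases in question. Since $\sum T_{\lambda,a}^*T_{\lambda,a}=1$, the right side of \eqref{eq:inner} is $\langle Z(v,x),Z_\Sigma\rangle$.

Thicken the arcs to disjoint bands $P_l$ that avoid $x$, and let $D$ be the disc that remains. Let $I_l$ and $I'_l$ be the incoming arcs of $P_l$, let $E_l$ be a model, and let $y_l$ be its operator. By Haag duality, $y_l^*y_l$ belongs to $\cala(I_l)\,\bar\otimes\,\cala(I'_l)$, and $\iota_{P_l}^*\iota_{P_l}$ is the action of that element. As $\iota_D^\Sigma\doteq\iota_{P_1}\cdots\iota_{P_k}$, we get
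\begin{equation}\label{eq:vac}
\langle Z(v,x),Z_\Sigma\rangle\doteq\Big\langle\prod\nolimits_l(y_l^*y_l)\,|v(x)\rangle,\;\Omega\Big\rangle_{V(D)}.
\end{equation}

The circle $\gamma_l$ cuts the double of $P_l$ into two pieces. Filling them in with the unit discs above gives bigons $Q_l\ni x_l$ and $Q'_l\ni x'_l$, with incoming arcs $I_l$ and $I'_l$. We identify their outgoing arcs with their incoming arcs by the reflection of the double. We claim that
\begin{equation}\label{eq:yy}
y_l^*y_l\doteq\sum_nQ_l[e_n(x_l)]\otimes Q'_l[e^n(x'_l)].
\end{equation}
The coordinate discs at $x_l$ and $x'_l$ extend to some radius $1/\rho>1$. So the series converges absolutely in norm, by Lemma~\ref{lem:pants} and Proposition~\ref{prop:annulus}.

To prove \eqref{eq:yy}, take matrix coefficients between finite energy vectors of the two discs that make up $(E_l)_{P_l}$. By Lemma~\ref{lem:pants}, (W4), and unitarity, the left side gives the four-point function of $\IV$ on the sphere $E_l\cup\bar E_l$. The right side gives the sewing, along $\gamma_l$, of the three-point functions on the two spheres obtained by cutting $E_l\cup\bar E_l$ along $\gamma_l$ and filling in. These are proportional, with a nonzero constant, by \eqref{eq:phisew} with all labels equal to the vacuum. This proves the claim.

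Now substitute \eqref{eq:yy} into \eqref{eq:vac}. The disc $D$, the $2k$ bigons, and the disc $\bar D$ together form the sphere in the definition of $\Psi$. So (W4) gives \eqref{eq:inner}.

Finally, a linear relation among the functions $\langle\phi_{\lambda,a}(v,x),\phi_{\lambda,b}\rangle$ is an endomorphism $h$ of the sector $V(\Sigma)$ such that $\langle hZ(v,x),Z_\Sigma\rangle=0$ for all $v$. For a small disc $B$ around $x$, the operator $\iota_B^\Sigma$ is a composite of operators with dense range. So the vectors $Z(v,x)$ span a dense subspace, and $h^*Z_\Sigma=0$. Since $Z_\Sigma$ is cyclic, $h=0$.
\end{proof}

\end{document}
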